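\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\title[Collapsing without curvature bounds]{Smoothing and nilpotent collapsing structure without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

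\begin{document}

\begin{abstract}
We prove a Reifenberg theorem for collapsed spaces. Let $X$ be a complete, locally compact length space. Suppose that each $\rho$-ball in $X$ is the image, under a local isometry, of a ball that is $\delta$-close to $\R^n$ at all scales about its center, and that these local isometries satisfy a qualitative injectivity condition. If $\delta\le\delta(n)$, then $X$ carries a smooth structure and a complete Riemannian metric with
\[
|\sec|\le C(n)\,\delta\rho^{-2}
\]
whose distance is uniformly bi-H\"older to the original one. No curvature bound and no noncollapsing is assumed.

It follows that the collapsing theory of Cheeger, Fukaya and Gromov holds for such spaces: there are equivariant nilmanifold fibrations of frame bundles, nilpotent Killing structures and invariant metrics. This applies to $\RCD$ spaces with the local rewinding Reifenberg condition, and it establishes the frame bundle form of Rong's singular fibration conjecture for them.

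The proof glues an atlas of unbounded multiplicity in a single step, with estimates that do not depend on the multiplicity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a manifold with bounded sectional curvature, small balls become almost Euclidean once their short loops are unwound. This paper proves the converse, for arbitrary length spaces.

Collapse with bounded curvature is well understood. By Gromov and Ruh \cite{Gr78,Ruh}, almost flat manifolds are infranilmanifolds. Fukaya \cite{F87,F88,F89} described collapse with bounded diameter by equivariant nilmanifold fibrations of frame bundles. Cheeger, Fukaya and Gromov \cite{CFG} removed the diameter bound. They found a sheaf of local nilpotent actions along all collapsed directions, and a nearby metric invariant under these actions.

Anderson's examples \cite{An} show that a bound on Ricci curvature does not suffice for any of these fibration theorems. Rong proposed to add the \emph{local rewinding Reifenberg condition}: the universal cover of each $\rho$-ball is almost Euclidean at all scales about a lift of the center. He conjectured that Fukaya's frame bundle picture then survives \cite[Conjecture 0.6, (0.6.1)]{Ro}.

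For smooth manifolds one can try to smooth the metric. This was done under bounds on conjugate radius or on weak harmonic norms in \cite{DWY,PWY}. It was done by Ricci flow in \cite{HKRX} when the universal cover is Reifenberg, and in \cite{HW} under a maximal rank hypothesis. Fibrations over smooth limits were obtained in \cite{Hu,Ro}. For $\RCD$ spaces these smoothing methods are unavailable, and the almost flat and regular fibration theorems were proved by other means in \cite{ZZ,W1}.

The strongest result so far is due to J.~Wang \cite{W2}. For $\RCD(-(n-1),n)$ spaces with the local rewinding Reifenberg condition, he constructs singular fibrations whose fibers are homeomorphic to infranilmanifolds, and an atlas of local fibrations with nested fibers. He also reports a proof of the Riemannian case of his fibration theorem by Cheng, Xu and Zhang, using Ricci flow; we have not seen it. Wang's results do not provide a frame bundle fibration, a Killing structure or an invariant metric. We show that all three exist, and that the Ricci bound is not needed.

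Fix $n\ge2$.

\begin{defn}\label{def:unw}
Let $(X,d)$ be a complete, locally compact length space. A \emph{$(\rho,\delta)$-unwinding} of $X$ is a family of local isometries
\[
\pi_x:(Y_x,\tilde x)\longrightarrow (X,x),\qquad x\in X,
\]
defined on pointed length spaces, with the following properties.
\begin{itemize}
\item[(U1)] The closed $\rho$-ball about $\tilde x$ is compact, and for $0<t\le\rho$,
\[
d_{\mathrm{GH}}\bigl(B_t(\tilde x),B_t(0^n)\bigr)\le\delta t .
\]
\item[(U2)] For each compact $K\subset X$ there is $s>0$ such that $\pi_x$ is injective on $B_s(a)$ whenever $x\in K$ and $a\in B_{\rho/2}(\tilde x)$.
\end{itemize}
\end{defn}

The maps $\pi_x$ need not be coverings. The number $s$ in (U2) enters no estimate, and (U2) is automatic when $X$ is a Riemannian manifold. An $\RCD$ space with the $(3\rho,\delta)$ local rewinding Reifenberg condition has a $(\rho,\delta)$-unwinding; see Section \ref{sec:ex}.

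\begin{thmA}[Collapsed Reifenberg theorem]
There are constants $\delta(n)>0$, $C=C(n)$ and $C_k=C_k(n)$ as follows. Let $(X,d)$ have a $(\rho,\delta)$-unwinding with $\delta\le\delta(n)$, and put $r=10^{-7}\rho$. Then $X$ has the structure of a smooth $n$-manifold, with a complete Riemannian metric $g$ such that:
\begin{enumerate}
\item $|\nabla^k\Rm_g|\le C_k\,\delta\rho^{-2-k}$ for all $k\ge0$;
\item $|d_g-d|\le C\delta\,(\rho+d)$;
\item for pairs of points with $d\le r$,
\[
(1-C\delta)\,(d/r)^{1+C\delta}\le d_g/r\le(1+C\delta)\,(d/r)^{1-C\delta};
\]
\item $\vol_g(B_r(x))\le C\,\cH^n(B_r(x))$ for all $x$, where the ball and the Hausdorff measure refer to $d$.
\end{enumerate}
If $X$ is a closed Riemannian manifold, the smooth structure can be taken to be the given one.
\end{thmA}

When $Y_x=X$, this is a form of the intrinsic Reifenberg theorem of Cheeger and Colding \cite[Appendix 1]{CC}. The curvature bound at a single scale is then due to Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite{FIKLN}. In the collapsed case those theorems apply only below the injectivity radius, so they give no uniform bound. Conversely, a complete manifold with $|\sec|\le\delta\rho^{-2}$ has a $(\rho,C\delta)$-unwinding. Thus Theorem A characterizes bounded curvature, up to small bi-H\"older changes of metric.

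The estimates are uniform enough to pass to collapsed limits. We write $F(X)$ for the orthonormal frame bundle of $(X,g)$.

\begin{thmB}[Equivariant nilpotent fibration]
Let $X_i$ be compact spaces with $(\rho,\delta)$-unwindings, $\delta\le\delta(n)$, that converge in the Gromov--Hausdorff sense to a compact space $X$. After passing to a subsequence, there are a closed Riemannian manifold $Z$ with an isometric $O(n)$-action, a bi-H\"older homeomorphism $Z/O(n)\cong X$, and commutative diagrams
\[
\begin{CD}
F(X_i) @>{\tilde f_i}>> Z\\
@VVV @VVV\\
X_i @>{f_i}>> X .
\end{CD}
\]
Each $\tilde f_i$ is a smooth $O(n)$-equivariant fiber bundle with nilmanifold fibers and affine structure group. The fibers of $f_i$ are infranilmanifolds, and $f_i$ is an $\epsilon_i$-Gromov--Hausdorff approximation for the original metrics, with $\epsilon_i\to0$.
\end{thmB}

This is the diagram predicted in \cite[(0.6.1)]{Ro}. Its Riemannian assertions are to be read for the smoothed metrics, since $X$ need not be isometric to a quotient of a smooth manifold. Without a diameter bound we obtain the following.

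\begin{thmC}[Nilpotent Killing structure]
Let $X$ and $g$ be as in Theorem A, and let $0<\eta\le1$. There is a smooth metric $g_\eta$ with
\[
e^{-\eta}g\le g_\eta\le e^{\eta}g,\qquad |\nabla^k\Rm_{g_\eta}|\le C(n,k,\eta)\rho^{-2-k},
\]
that admits a nilpotent Killing structure in the sense of \cite{CFG}. The orbits are compact and have $g_\eta$-diameter less than $\eta\rho$. The orbit of $x$ has positive dimension whenever $\cH^n(B_\rho(x))<\epsilon(n,\eta)\rho^n$.
\end{thmC}

Other theorems on bounded curvature transfer in the same way.

\begin{corollary}\label{cor:top}
Consider compact spaces $X$ with a $(\rho,\delta)$-unwinding, $\delta\le\delta(n)$.
\begin{enumerate}
\item If $\diam X\le\rho$, then $X$ is homeomorphic to an infranilmanifold. It is diffeomorphic to one if $X$ is a Riemannian manifold.
\item The minimal volume of $X$, with the smooth structure of Theorem A, is at most $C\rho^{-n}\cH^n(X)$. The same kind of bound holds for its Euler characteristic, Pontryagin numbers and simplicial volume.
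\item For each $D$, the simply connected $X$ with finite $\pi_2$ and $\diam X\le D\rho$ fall into finitely many homeomorphism types.
\end{enumerate}
\end{corollary}

The next class has neither a uniform lower sectional curvature bound nor a uniform lower Ricci bound. Kapovitch \cite{Ka} proved an almost flat theorem and a regular fibration theorem for it.

\begin{corollary}\label{cor:mixed}
Given $K$, $N<\infty$ and $\delta>0$, there is $\rho(n,N,K,\delta)>0$ such that every complete weighted $n$-manifold with $\sec\le1$ and Bakry--\'Emery curvature $\mathrm{Ric}_{f,N}\ge-K$ has a $(\rho,\delta)$-unwinding. Hence Theorems A, B and C apply to these manifolds.
\end{corollary}

Finally, unwindings can always be replaced by local universal covers.

\begin{corollary}\label{cor:cover}
If $X$ has a $(\rho,\delta)$-unwinding with $\delta\le\delta(n)$, then $X$ satisfies the $(c(n)\rho,\delta)$ local rewinding Reifenberg condition.
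\end{corollary}

Here is the idea of the proof of Theorem A. As in the work of Reifenberg \cite{Re} and in \cite{CC}, we approximate $Y_x$ by a smooth manifold at each dyadic scale and compose diffeomorphisms between consecutive approximations. The result must descend to $X$, so the atlas at each scale must be invariant under the local deck transformations. Such an atlas has unbounded multiplicity, and its charts cannot be glued one after another. Instead we realize all of them as $n$-dimensional submanifolds of one weighted $\ell^2$ space, where they are $C^k$-close to each other. A single equation, formed from their averaged nearest point and tangent projections, cuts out a smooth manifold. The estimates depend on the total weight of the charts and not on their number.

The use of a function space to make a smoothing independent of the chart goes back to Petersen, Wei and Ye \cite{PWY}. Defining a manifold by averaged projections is an idea of Fefferman, Mitter and Narayanan \cite{FMN}.

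Two limitations should be noted. We say nothing about the second half of Rong's conjecture, in which the local covers are only noncollapsed. Also, Theorems B and C use the classical theory, whereas the construction in \cite{W2} is independent of it. The proof of Theorem A is self-contained.

Section 2 fixes notation and quotes the classical results. Section 3 gives examples and proves Corollary \ref{cor:mixed}. Section 4 shows that the spaces $Y_x$ at nearby points agree. Section 5 builds the smooth model at one scale, and Section 6 proves Theorem A. Section 7 deduces the remaining statements.

\section{Preliminaries}

The letters $C$, $c$ and $C_k$ denote positive constants depending only on $n$ (and $k$); their values may change. We always assume that $\delta$ is small in terms of $n$.

\subsection{Charts}
An \emph{$\eta$-chart} on a ball $B_t(a)$ in a length space is a map $u:B_t(a)\to\R^n$ with $u(a)=0$ that changes distances by at most $\eta$ and has $\eta$-dense image in $B_t(0)$. It need not be continuous. Condition (U1) gives a $C\delta t$-chart on $B_t(\tilde x)$. The restriction of an $\eta$-chart to a smaller ball is, after a translation, a $C\eta$-chart.

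\begin{lemma}\label{lem:charts}
\begin{enumerate}
\item If $u,u'$ are $\delta t$-charts on $B_t(a)$, there is an isometry $\tau$ of $\R^n$ with $|u'-\tau u|\le C\delta t$.
\item For each $\epsilon>0$ there is $\delta(n,\epsilon)>0$ as follows. If $F:B_t(a)\to B_t(a')$ is a $1$-Lipschitz surjection and both balls have $\delta t$-charts, then $F$ changes distances by at most $\epsilon t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=1$. For (1), polarization gives
\[
|\langle u'(b),u'(b')\rangle-\langle u(b),u(b')\rangle|\le C\delta .
\]
Choose $b_i$ with $u(b_i)$ within $\delta$ of $e_i/2$. The vectors $2u'(b_i)$ are $C\delta$-close to an orthonormal basis, and we let $\tau$ send $(e_i)$ to this basis. If (2) failed, a limit would be a $1$-Lipschitz surjection of the closed Euclidean unit ball onto itself that is not an isometry. No such map exists \cite[Theorem 1.6.15]{BBI}.
\end{proof}

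\subsection{Lifting of curves}
A local isometry $\pi:Y\to X$ of length spaces is a map that sends a neighborhood of each point isometrically onto an open set. It preserves lengths and is $1$-Lipschitz. If the closed $t$-ball about $a$ is compact, each curve of length at most $t$ starting at $\pi(a)$ has a unique lift starting at $a$. A loop \emph{closes at $a$} if this lift is a loop.

Let $\pi':Y'\to X$ be another local isometry. A continuous map $F$ from a subset of $Y$ to $Y'$ is \emph{over $X$} if $\pi'F=\pi$. Two maps over $X$ that are defined on a ball and agree at one point coincide.

\begin{lemma}\label{lem:lift}
Let $\pi(a)=\pi'(a')$, and assume that all loops of length less than $4t$ at this point lift at $a$ and at $a'$. Suppose that those which close at $a$ also close at $a'$. Then there is a map $F:B_t(a)\to B_t(a')$ over $X$ with $F(a)=a'$, and it is a $1$-Lipschitz surjection. If the same such loops close at $a$ and at $a'$, then $F$ is an isometry.
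\end{lemma}

\begin{proof}
Join $a$ to $b$ by a curve of length less than $t$, project it, and lift it at $a'$. Let $F(b)$ be the endpoint. Given $b,b'\in B_t(a)$, two such curves and an almost shortest curve from $b$ to $b'$ form a loop of length less than $4t$. Its projection closes at $a'$. Hence $F$ is well defined and $1$-Lipschitz. Lifting in the other direction shows that $F$ is onto. In the last case the construction also yields a $1$-Lipschitz inverse.
\end{proof}

\subsection{Collapse with bounded curvature}
The following results are used only in Section 7.

\begin{theorem}[\cite{Gr78,Ruh}]\label{thm:GR}
A closed $n$-manifold with $|\sec|\diam^2\le\epsilon(n)$ is diffeomorphic to an infranilmanifold.
\end{theorem}

\begin{theorem}[\cite{F88,F89,CFG}; see also {\cite[Theorem 0.2]{Ro}}]\label{thm:Fuk}
Let $M_i\to X'$ be a convergent sequence of closed $n$-manifolds with uniform bounds on the diameter and on each $|\nabla^k\Rm|$. After passing to a subsequence, there are a closed Riemannian manifold $Z$ with an isometric $O(n)$-action, such that $Z/O(n)=X'$, and smooth equivariant fiber bundles $F(M_i)\to Z$ with nilmanifold fibers and affine structure group. The induced maps $M_i\to X'$ are $\epsilon_i$-approximations, $\epsilon_i\to0$, with infranilmanifold fibers.
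\end{theorem}

\begin{theorem}[{\cite[Theorems 1.3 and 1.7]{CFG}}]\label{thm:CFG}
Given $\eta>0$, there are $\rho_1>0$ and $k_1$, depending on $n$ and $\eta$, as follows. A complete $n$-manifold with $|\sec_g|\le1$ has a metric $g_\eta$, with $e^{-\eta}g\le g_\eta\le e^\eta g$ and $|\nabla^k\Rm|\le C(n,k,\eta)$, that carries a nilpotent Killing structure with compact orbits of diameter less than $\eta$. On a neighborhood of each $\rho_1$-ball, the structure is given by an isometric action of a connected nilpotent Lie group on a normal cover. This cover has injectivity radius at least $\rho_1$ at the lifts of the center, and the nilpotent group contains a subgroup of index at most $k_1$ of the deck group.
\end{theorem}

\begin{theorem}[\cite{CFG}; see {\cite[Section 5.5]{W2}}]\label{thm:inj}
There is $\rho_0=\rho_0(n)\in(0,1]$ such that, in a complete $n$-manifold with $|\sec|\le1$, the universal cover of each $\rho_0$-ball has injectivity radius at least $\rho_0/3$ at the lifts of the center.
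\end{theorem}

\section{Examples}\label{sec:ex}

\subsection{Local universal covers}
Let $X$ be an $\RCD$ space, and let $Y_x$ be the universal cover of $B_{3\rho}(x)$ with its length metric. Closed balls about $\tilde x$ of radius less than $3\rho$ are compact. So (U1) is exactly the $(3\rho,\delta)$ local rewinding Reifenberg condition of \cite{W2}.

By \cite{W0}, sufficiently short loops near a given compact set contract within distance $\rho$ of their base points. This gives (U2). No other property of $\RCD$ spaces is used below.

\subsection{Exponential maps and rough metrics}
Let $M$ be complete with $|\sec|\le1$. Let $Y_x$ be the ball of radius $\pi/2$ in $T_xM$, with the metric pulled back by $\exp_x$. By Rauch's theorem this is a $(\rho,C\rho^2)$-unwinding for each $\rho\le1$.

Any length metric on $M$ that is $(1+\delta)$-bi-Lipschitz to the given one inherits a $(\rho/2,C(\rho^2+\delta))$-unwinding. Examples are continuous conformal changes and Finsler metrics close to the Riemannian one. They may be arbitrarily collapsed, and in general they satisfy no curvature bound.

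The flat torus $\R^n/\epsilon\mathbb Z^n$ already shows the difficulty in Theorem A. An atlas of unit balls in $\R^n$ that is invariant under the deck group has multiplicity at least $c\epsilon^{-n}$.

\subsection{Mixed curvature bounds}
\begin{proof}[Proof of Corollary \ref{cor:mixed}]
Define $Y_x\subset T_xM$ as above. Since $\sec\le1$, its metric dominates the metric of the unit sphere in normal coordinates, and the closed unit ball about $\tilde x=0$ has convex boundary. With the lifted measure this ball is an $\RCD(-K,N)$ space \cite{Han}.

Suppose that (U1) fails for a sequence of such spaces at radii $t_i\to0$. Rescale by $t_i^{-1}$, normalize the measures, and take a pointed limit $(W,w)$. It is an $\RCD(0,N)$ space. By the comparison with the sphere, straight segments through $0$ are minimizing. So every point of $W$ lies on a line through $w$. The splitting theorem \cite{Gi} gives $W=\R^m$.

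Suppose that the rays in unit directions $v_i,v_i'$ converge to rays in directions $v,v'\in\R^m$, and that $\angle(v_i,v_i')\to\theta$. The comparison gives $\angle(v,v')\ge\theta$. Applied to $-v_i$, it gives $\angle(-v,v')\ge\pi-\theta$. Hence $\angle(v,v')=\theta$. So the distance on $B_{t_i}(\tilde x_i)$ differs from the Euclidean distance of the tangent space by $o(t_i)$. This is a contradiction.
\end{proof}

\section{Comparison of unwindings}

Definition \ref{def:unw} concerns only the center of each $Y_x$, and it does not relate different $Y_x$ to each other. We first remove both defects. For $\RCD$ spaces, a volume argument serves the same purpose in \cite[Section 7.1]{W2}.

\begin{proposition}\label{prop:coh}
Let $x\in X$, $a\in B_{\rho/1000}(\tilde x)$ and $z=\pi_x(a)$. There is a unique isometry $B_{\rho/1000}(\tilde z)\to B_{\rho/1000}(a)$ over $X$ that sends $\tilde z$ to $a$.
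\end{proposition}

Fix $x_0\in X$. For $s\le\rho/100$ and $t\le\rho/2$, consider the following statement.

\begin{quote}
$\mathbf P(s,t)$: Let $x\in X$ and $a\in Y_x$ satisfy $d(x_0,x)+d(\tilde x,a)<t$, and put $z=\pi_x(a)$. Every loop of length less than $s$ that closes at $\tilde z$ also closes at $a$.
\end{quote}

All curves lifted in this section are short enough for their lifts to exist by (U1).

\begin{lemma}\label{lem:inv}
Assume $\mathbf P(s,t)$. Let $d(x_0,z)<t-s$, $b\in B_{s/4}(\tilde z)$ and $w=\pi_z(b)$. Then there is an isometry $B_{s/8}(\tilde w)\to B_{s/8}(b)$ over $X$ sending $\tilde w$ to $b$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a loop at $w$ of length less than $s/2$. If it closes at $\tilde w$, then it closes at $b$ by $\mathbf P(s,t)$.

Conversely, suppose that it closes at $b$. Let $\sigma$ be the projection of a curve from $\tilde z$ to $b$ of length less than $s/4$, and let $\bar\sigma$ be its reverse. Then $\sigma\lambda\bar\sigma$ has length less than $s$ and closes at $\tilde z$. Let $b'\in Y_w$ be the endpoint of the lift of $\bar\sigma$ at $\tilde w$. By $\mathbf P(s,t)$ for the pair $(w,b')$, the loop $\sigma\lambda\bar\sigma$ closes at $b'$. So $\lambda$ closes at $\tilde w$. Now apply Lemma \ref{lem:lift}.
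\end{proof}

The next lemma reaches further from the center. Its proof is the center of mass argument that excludes small groups of isometries.

\begin{lemma}\label{lem:small}
Assume $\mathbf P(s,t)$. Let $d(x_0,y)<t-3s$, $a\in B_{2s}(\tilde y)$ and $z=\pi_y(a)$. Then every loop of length less than $s/4$ that closes at $a$ also closes at $\tilde z$.
\end{lemma}

\begin{proof}
By $\mathbf P(s,t)$ and Lemma \ref{lem:lift}, there is a $1$-Lipschitz surjection $F:B_{s/4}(\tilde z)\to B_{s/4}(a)$ over $X$ with $F(\tilde z)=a$. It suffices to show that $F^{-1}(a)=\{\tilde z\}$. Both balls have $C\delta s$-charts, the second by restriction from $B_{3s}(\tilde y)$. By Lemma \ref{lem:charts}(2), the fibers of $F$ have diameter at most $s/1000$.

Suppose that $F(b)=a$ with $b\ne\tilde z$. Lemma \ref{lem:inv} gives an isometry $\gamma:B_{s/8}(\tilde z)\to B_{s/8}(b)$ over $X$ with $\gamma(\tilde z)=b$. By uniqueness of maps over $X$, we have $F\gamma=F$, and $\gamma$ has no fixed point. For $e\in B_{s/16}(\tilde z)$, the fiber of $F$ through $e$ is finite and $\gamma$ permutes it. So the orbit $\mathcal O(e)$ of $e$ under $\gamma$ is finite, with diameter $D=D(e)\in(0,s/1000]$.

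By Lemma \ref{lem:inv} and (U1), the ball $B_{4D}(e)$ has a $C\delta D$-chart $u$. Let $\xi$ be the barycenter of the points $u(q)$, $q\in\mathcal O(e)$. Choose $e'$ with $|u(e')-\xi|\le C\delta D$; then $d(e,e')\le2D$. Let $f(p)$ be the mean of $d(p,q)^2$ over $q\in\mathcal O(e)$. This function is $\gamma$-invariant, and on $B_{4D}(e)$ it differs from $|u(p)-\xi|^2$ by a constant, up to an error $C\delta D^2$. Since $\mathcal O(e')\subset B_{4D}(e)$, every $p\in\mathcal O(e')$ satisfies $|u(p)-\xi|\le C\sqrt\delta D$. Hence $D(e')\le D/2$.

Iterate this step, starting from $e=\tilde z$. We obtain a Cauchy sequence within distance $s/250$ of $\tilde z$ whose limit is fixed by $\gamma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coh}]
We claim that $\mathbf P(s,t)$ implies $\mathbf P(2s,t-3s)$. Let $d(x_0,x)+d(\tilde x,a)<t-3s$ and $z=\pi_x(a)$. Let $\lambda$ be a loop of length less than $2s$ that closes at $\tilde z$. Divide its lift into arcs of length less than $s/100$ by points $p_0=\tilde z,p_1,\dots,p_k=\tilde z$.

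Take a $C\delta s$-chart $u$ on $B_{2s}(\tilde z)$. For $0\le j\le100$, choose $p_{i,j}$ with
\[
\bigl|u(p_{i,j})-\tfrac j{100}u(p_i)\bigr|\le C\delta s,\qquad p_{i,100}=p_i,\qquad p_{i,0}=p_{0,j}=p_{k,j}=\tilde z .
\]
Join neighboring vertices of this grid by shortest curves, except that for $j=100$ we use the given arcs. All edges have length less than $s/50$.

By Lemma \ref{lem:small}, the projection of each quadrilateral closes at $\tilde w$, where $w$ is the projection of one of its vertices. By $\mathbf P(s,t)$, it therefore closes at every point of $Y_x$ above $w$ within distance $2s$ of $a$. Project the paths $p_{i,0},p_{i,1},\dots,p_{i,100}$, which have length less than $2s$, and lift them at $a$. Call the lifted vertices $a_{i,j}$. Induction on $j$ shows that the edge from $p_{i,j}$ to $p_{i+1,j}$ lifts to a curve from $a_{i,j}$ to $a_{i+1,j}$. For $j=100$ this says that $\lambda$ closes at $a$, which proves the claim.

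By (U2), $\mathbf P(s,\rho/2)$ holds for $s=2^{-m}\rho/100$ when $m$ is large. Applying the claim $m$ times decreases $t$ by less than $3\rho/100$. So $\mathbf P(\rho/100,\rho/4)$ holds. Lemma \ref{lem:inv}, with $z=x_0$, proves the proposition at the arbitrary point $x_0$.
\end{proof}

\section{Smooth models}\label{sec:model}

Let $r=10^{-7}\rho$ and $0<s\le r$. Choose a maximal $s/10$-separated set $\mathcal N\subset X$. For each $\nu\in\mathcal N$, choose a $C\delta s$-chart on $B_{100s}(\tilde\nu)$. These are the only choices at scale $s$, and they are made once for the whole of $X$.

Now fix $x$ and write $(Y,o)=(Y_x,\tilde x)$ and $\pi=\pi_x$. By Proposition \ref{prop:coh}, every ball of radius $t\le10^4r$ centered in $B_{10^4r}(o)$ has a $C\delta t$-chart. In this section we rescale so that $s=1$; thus $r\ge1$. We say that a smooth map is $O(\delta)$ if its $C^k$ norm is at most $C_k\delta$ for every $k$. For points, the same symbol denotes an error at most $C\delta$.

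\subsection{A weighted atlas}
Let $A=\pi^{-1}(\mathcal N)\cap B_{1000r}(o)$, a finite set. Proposition \ref{prop:coh} transfers the chart at $\pi(\alpha)$ to a chart $u_\alpha$ on $B_{100}(\alpha)$, for each $\alpha\in A$. Put
\[
m_\alpha=1\big/\#\bigl(\pi^{-1}(\pi(\alpha))\cap B_{1/10}(\alpha)\bigr).
\]
By the same proposition, $m_\alpha$ depends only on $\pi(\alpha)$.

\begin{lemma}\label{lem:weight}
For $y\in B_{500r}(o)$,
\[
\sum_{\alpha\in B_{1/5}(y)}m_\alpha\ge1,\qquad\sum_{\alpha\in B_{100}(y)}m_\alpha\le C .
\]
\end{lemma}

\begin{proof}
Some $\alpha\in A$ lies within $1/10$ of $y$. The lifts of $\pi(\alpha)$ in $B_{1/10}(\alpha)$ have total weight $1$.

For the upper bound, use a chart to cover $B_{100}(y)$ by $C$ sets of diameter less than $1/10$. Since $\mathcal N$ is $1/10$-separated, each set contains lifts of at most one point of $\mathcal N$. Their total weight is at most $1$.
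\end{proof}

Let $H=\R^A$ with the norm $\|z\|^2=\sum m_\alpha z_\alpha^2$. No constant below depends on $\dim H$. Let $\psi(t)=\exp(1/(t-4))$ for $t<4$, and $\psi(t)=0$ for $t\ge4$. Define
\[
\Phi:Y\to H,\qquad\Phi(y)=\bigl(\psi(d(y,\alpha)^2)\bigr)_{\alpha\in A}.
\]

\subsection{Local models}
Let $u$ be a $C\delta$-chart on $B_t(b)$, where $40\le t\le100$ and $b\in B_{400r}(o)$. Its \emph{model} is the smooth map
\[
E_u:B_{30}(0)\to H,\qquad E_u(\xi)=\bigl(\psi(|\xi-u(\alpha)|^2)\bigr)_{\alpha\in A},
\]
where the entries with $\alpha\notin B_t(b)$ are zero.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item We have $\|E_u\|_{C^k}\le C_k$, $\|E_u(\xi)\|\ge c$, and
\[
\|E_u(\xi)-E_u(\xi')\|\ge c\min\{1,|\xi-\xi'|\}.
\]
\item For $y\in B_{12}(b)$, we have $\|E_u(u(y))-\Phi(y)\|\le C\delta$.
\item Let $u'$ be another such chart, with center within $12$ of $b$. Let $\tau$ be an isometry with $|u'-\tau u|\le C\delta$ on $B_{15}(b)$. Then $E_{u'}\circ\tau-E_u=O(\delta)$ on $B_{12}(0)$.
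\end{enumerate}
\end{lemma}

\begin{proof}
The upper bounds in (1)--(3) hold entry by entry. In (3), only entries with $\alpha\in B_{15}(b)$ can be nonzero. Lemma \ref{lem:weight} turns these bounds into bounds in $H$.

For the lower bounds, let $v=(\xi-\xi')/|\xi-\xi'|$ and choose $y$ with $|u(y)-\xi-v|\le C\delta$. Every $\alpha\in B_{1/5}(y)$ satisfies $|u(\alpha)-\xi-v|<1/4$. Therefore
\[
|u(\alpha)-\xi|^2<2,\qquad|u(\alpha)-\xi'|^2-|u(\alpha)-\xi|^2\ge|\xi-\xi'| .
\]
These $\alpha$ have total weight at least $1$. Since $\psi$ is nonincreasing and $\psi'\le-c$ on $[0,3]$, both lower bounds follow.
\end{proof}

Fix $\epsilon=\epsilon(n)$, small compared with the constants in Lemma \ref{lem:model}(1). Let $T_u$ be the open $\epsilon$-neighborhood of $E_u(B_{25}(0))$. For $z\in T_u$, the set where $\|z-E_u(\xi)\|<\epsilon$ lies in a ball of radius $C\epsilon$. On this ball the Hessian of $\xi\mapsto\|z-E_u(\xi)\|^2$ is at least $c$. So this function has a unique minimizer $\sigma_u(z)\in\R^n$. Put
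\[
P_u(z)=E_u(\sigma_u(z)),\qquad Q_u(z)=\text{the orthogonal projection onto }\operatorname{im}dE_u(\sigma_u(z)).
\]
The point $\sigma_u(z)$ solves the $n$ equations $\langle z-E_u(\xi),\partial_iE_u(\xi)\rangle=0$, whose Jacobian in $\xi$ is uniformly invertible. By implicit differentiation, $\sigma_u$, $P_u$ and $Q_u$ have uniformly bounded derivatives of every order. Moreover, they change by $O(\delta)$ when $E_u$ does. For $u=u_\alpha$ we write $E_\alpha,T_\alpha,\sigma_\alpha,P_\alpha,Q_\alpha$.

For $\beta\in A\cap B_{200r}(o)$, define the open set
\[
U_\beta=\{z\in T_\beta:\ |\sigma_\beta(z)|<5,\ \|z-P_\beta(z)\|<\epsilon/8\}.
\]
If $d(\alpha,\beta)\le12$, let $\tau_{\alpha\beta}$ be an isometry with $|u_\alpha-\tau_{\alpha\beta}u_\beta|\le C\delta$ on $B_{15}(\beta)$. By Lemma \ref{lem:model}(3), $U_\beta\subset T_\alpha$, and on $U_\beta$,
\begin{equation}\label{eq:close}
\sigma_\alpha=\tau_{\alpha\beta}\sigma_\beta+O(\delta),\qquad P_\alpha=P_\beta+O(\delta),\qquad Q_\alpha=Q_\beta+O(\delta).
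\end{equation}

\subsection{Gluing the models}
Fix a smooth cutoff $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[4,\infty)$. For $\alpha\in A\cap B_{300r}(o)$, define
\[
\theta_\alpha(z)=\chi\bigl(|\sigma_\alpha(z)|^2\bigr)\,\chi\bigl(16\epsilon^{-2}\|z-P_\alpha(z)\|^2\bigr)
\]
on $T_\alpha$. Extended by zero, this is a smooth function on $H$.

Let $z\in U_\beta$. If $\theta_\alpha(z)\ne0$, then $\|P_\alpha(z)-P_\beta(z)\|<\epsilon$. Both vectors have norm at least $c>\epsilon$, so their supports meet. This forces $d(\alpha,\beta)<12$. On the other hand, choose $y$ with $|u_\beta(y)-\sigma_\beta(z)|\le C\delta$. By \eqref{eq:close}, $\theta_\alpha(z)=1$ for all $\alpha\in B_{1/5}(y)$. So Lemma \ref{lem:weight} gives $1\le\sum m_\alpha\theta_\alpha(z)\le C$. On $U=\bigcup U_\beta$, the functions
\[
w_\alpha=\frac{m_\alpha\theta_\alpha}{\sum_{\alpha'}m_{\alpha'}\theta_{\alpha'}}
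\qquad\text{thus satisfy}\qquad
\sum_\alpha w_\alpha=1,\quad\sum_\alpha|D^kw_\alpha|\le C_k .
\]
The last bound is what replaces bounded multiplicity.

Set $P=\sum w_\alpha P_\alpha$ and $Q=\sum w_\alpha Q_\alpha$. Let $\Pi(z)$ be the spectral projection of the self-adjoint operator $Q(z)$ for the interval $(1/2,\infty)$. By \eqref{eq:close} and the Cauchy integral formula for $\Pi$,
\begin{equation}\label{eq:avg}
P=P_\beta+O(\delta),\qquad\Pi=Q_\beta+O(\delta)\qquad\text{on }U_\beta .
\end{equation}
Define
\[
M=\{z\in U:\ (I-\Pi(z))(z-P(z))=0\},\qquad g_M=\sum_\alpha w_\alpha\,\sigma_\alpha^*g_{\R^n}\big|_M .
\]

\begin{proposition}\label{prop:M}
The set $M$ is a smooth $n$-dimensional submanifold of $U$. For each $\beta$, the map $\sigma_\beta:M\cap U_\beta\to B_5(0)$ is a diffeomorphism, with inverse $E_\beta+O(\delta)$. The transition maps between these coordinates are $\tau_{\alpha\beta}+O(\delta)$. In each of them, $g_M=g_{\R^n}+O(\delta)$.
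\end{proposition}

\begin{proof}
Points of $U_\beta$ are uniquely of the form $z=E_\beta(\xi)+v$, where $|\xi|<5$, $v\perp\operatorname{im}dE_\beta(\xi)$ and $\|v\|<\epsilon/8$. By \eqref{eq:avg}, $I-Q_\beta(z)$ is injective on the image of $I-\Pi(z)$. So $z\in M$ if and only if $v=G(z)$, where
\[
G(z)=(z-P_\beta(z))-(I-Q_\beta(z))(I-\Pi(z))(z-P(z)).
\]
The vector $G(z)$ is normal to $E_\beta$ at $\xi$. It would vanish if $P=P_\beta$ and $\Pi=Q_\beta$, so $G=O(\delta)$ by \eqref{eq:avg}. For each $\xi$, the contraction principle gives a unique solution $v(\xi)$. By the implicit function theorem, $v$ is smooth and $v=O(\delta)$. The remaining assertions follow from \eqref{eq:close} and the bounds on $w_\alpha$.
\end{proof}

In particular, the nearest point projection $\Pr$ onto $M$ is defined and smooth on a neighborhood of definite size of $E_\beta(B_{9/2}(0))$. There it satisfies $\sigma_\beta\circ\Pr=\sigma_\beta+O(\delta)$. Define the continuous map
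\[
p=\Pr\circ\,\Phi:B_{100r}(o)\to M .
\]
By Lemma \ref{lem:model}(2),
\begin{equation}\label{eq:p}
|\sigma_\beta(p(y))-u_\beta(y)|\le C\delta\qquad\text{for }y\in B_4(\beta).
\end{equation}

\subsection{Change of scale}
We use primes for the objects at scale $1/2$, keeping the same unit of length. Thus $u'_\alpha$ is a chart on $B_{50}(\alpha)$, and $\sigma'_{\beta'}$ maps $M'\cap U'_{\beta'}$ onto $B_{5/2}(0)$. Each $u'_\alpha$ also has a model $E_{u'_\alpha}$ at scale $1$, with values in $H$. On the part of $M'$ covered by the $U'_{\beta'}$ with $\beta'\in B_{100r}(o)$, define
\[
q(z')=\Pr\Bigl(\sum_{\alpha\in A'}w'_\alpha(z')\,E_{u'_\alpha}\bigl(\sigma'_\alpha(z')\bigr)\Bigr)\in M .
\]

\begin{lemma}\label{lem:q}
Let $\beta\in A$ and $\beta'\in A'\cap B_{100r}(o)$, with $d(\beta,\beta')\le1$. Let $\tau$ be an isometry with $|u_\beta-\tau u'_{\beta'}|\le C\delta$ on $B_{15}(\beta')$. Then
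\[
\sigma_\beta\circ q\circ(\sigma'_{\beta'})^{-1}=\tau+O(\delta)\qquad\text{on }B_{5/2}(0).
\]
In particular, this map is $(1+C\delta)$-bi-Lipschitz.
\end{lemma}

\begin{proof}
Apply \eqref{eq:close} at scale $1/2$, and then Lemma \ref{lem:model}(3) twice. For every $\alpha$ that contributes to the sum, we obtain
\[
E_{u'_\alpha}\circ\sigma'_\alpha=E_{u'_{\beta'}}\circ\sigma'_{\beta'}+O(\delta)=E_\beta\circ\tau\circ\sigma'_{\beta'}+O(\delta).
\]
The weighted sum satisfies the same estimate. Now use $\sigma_\beta\circ\Pr=\sigma_\beta+O(\delta)$ and $\sigma_\beta\circ E_\beta=\mathrm{Id}$.
\end{proof}

\begin{remark}[Locality]\label{rem:local}
A point $z\in M\cap U_\beta$ is the sum of $P(z)$ and a vector in the image of $Q(z)$. Hence it is supported in $B_{10}(\beta)$. The formulas for $M$, $\sigma_\beta$, $g_M$, $p$ and $q$ near $z$ involve only the distances, weights and charts in $B_{200}(\beta)$. An isometry over $X$ between two such balls, possibly in different spaces $Y_x$, preserves these data. For the charts, this follows from the uniqueness in Proposition \ref{prop:coh}. So the isometry identifies the corresponding parts of $M$, together with all the maps above.
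\end{remark}

\section{Construction of the smooth metric}

Perform the construction of Section \ref{sec:model} at the scales $r_j=2^{-j}r$, $j\ge0$, in the original unit of length. This gives sets $A_j$, manifolds $M_j$, and maps $p_j$ and $q_j$, where $q_j$ goes from $M_{j+1}$ to $M_j$.

\subsection{The limit map}
For $y\in B_{50r}(o)$, choose $\beta_j\in A_j$ within $r_j/10$ of $y$. Write $\sigma_j$ and $u_j$ for the coordinates and the chart at $\beta_j$; we call these the \emph{coordinates at $y$}. By Lemma \ref{lem:q}, the map
\[
T_j=\sigma_j\circ q_j\circ\sigma_{j+1}^{-1}:B_{5r_{j+1}}(0)\to B_{5r_j}(0)
\]
is $C\delta$-close to an isometry in the scale invariant $C^1$ norm. It is $(1+C\delta)$-bi-Lipschitz, and
\begin{equation}\label{eq:T}
|T_j(u_{j+1}(y))-u_j(y)|\le C\delta r_j .
\end{equation}
Since $(1+C\delta)r_{j+1}\le\frac34r_j$, downward induction on $j$ from \eqref{eq:p} and \eqref{eq:T} gives
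\[
\bigl|\sigma_j(q_j\cdots q_{k-1}p_k(y))-u_j(y)\bigr|\le C\delta r_j\qquad(k\ge j),
\]
with $C$ independent of $j$ and $k$. Replacing $k$ by $k+1$ moves the point by at most $C\delta r_k(1+C\delta)^{k-j}$, which is summable in $k$. So the limits
\[
h_j(y)=\lim_{k\to\infty}q_j\cdots q_{k-1}p_k(y)\in M_j
\]
exist, and $h_j=q_jh_{j+1}$. By Proposition \ref{prop:M},
\begin{equation}\label{eq:h}
|\sigma_\beta(h_j(y))-u_\beta(y)|\le C\delta r_j\qquad\text{for }\beta\in A_j\cap B_{4r_j}(y).
\end{equation}

\begin{lemma}\label{lem:kappa}
Let $\beta\in A_0\cap B_{20r}(o)$, and let $\kappa=\sigma_\beta\circ h_0:B_{4r}(\beta)\to\R^n$. Then $|\kappa-u_\beta|\le C\delta r$. For $d=d(y,y')\le r$,
\begin{equation}\label{eq:holder}
(1-C\delta)(d/r)^{1+C\delta}\le|\kappa(y)-\kappa(y')|/r\le(1+C\delta)(d/r)^{1-C\delta}.
\end{equation}
The map $\kappa$ is a homeomorphism onto its image, and the image contains $B_{3r}(0)$.
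\end{lemma}

\begin{proof}
The first assertion is \eqref{eq:h}. Suppose that $r_{j+1}<d\le r_j$, and use the coordinates at $y$. By \eqref{eq:h}, $h_i(y)$ and $h_i(y')$ lie in these coordinate domains for all $i\le j$, and
\[
\bigl|\,|\sigma_jh_j(y)-\sigma_jh_j(y')|-d\,\bigr|\le C\delta d .
\]
Apply $T_{j-1},\dots,T_0$, and then the transition to $\sigma_\beta$. The ratio $|\kappa(y)-\kappa(y')|/d$ lies between $(1+C\delta)^{-j-1}$ and $(1+C\delta)^{j+1}$. Since $2^j\le r/d$, this gives \eqref{eq:holder}. Together with the first assertion, it shows that $\kappa$ is a homeomorphism onto its image.

Now let $z_0\in M_0$ with $|\sigma_\beta(z_0)|<3r$. Say that $z\in M_j$ is \emph{near} $y$ if it is within $C\delta r_j$ of $u_j(y)$ in the coordinates at $y$. Because charts have dense image, $z_0$ is near some $y_0$.

Suppose that $z_j$ is near $y_j$. By \eqref{eq:T} and the inverse function theorem, $z_j=q_j(z_{j+1})$ for some $z_{j+1}$ within $C'\delta r_j$ of $u_{j+1}(y_j)$. By density again, $z_{j+1}$ is near a point $y_{j+1}$ with $d(y_j,y_{j+1})\le C''\delta r_j$. The constant in the definition of ``near'' comes only from the density of charts and the transition maps, so none of the constants grows with $j$.

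The points $y_j$ converge to some $y\in B_{4r}(\beta)$. In the coordinates at $y$, both $z_j$ and $h_j(y)$ are within $C\delta r_j$ of $u_j(y)$, for every $j$. Applying $T_{j-1},\dots,T_0$, we see that $z_0$ and $h_0(y)$ are within $C\delta r_j(1+C\delta)^j$ of each other. Letting $j\to\infty$ gives $z_0=h_0(y)$.
\end{proof}

\subsection{Descent to the base}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{lem:kappa}, $h_0$ is a local homeomorphism on $B_{10r}(\tilde x)$. Pull back the smooth structure and the metric of $M_0$. The maps $\kappa$ become smooth coordinates, in which the metric $\tilde g$ is $C_k\delta$-close to the Euclidean metric in each scale invariant $C^k$ norm.

Let $a\in B_{10r}(\tilde x)$ and $z=\pi_x(a)$. Apply Remark \ref{rem:local}, at all the scales $r_j$, to the isometry of Proposition \ref{prop:coh}. It identifies the smooth structure and metric near $\tilde z$ with those near $a$. Therefore these structures descend to a smooth structure and a Riemannian metric $g$ on $X$, for which each $\pi_x$ is a Riemannian local isometry on $B_{10r}(\tilde x)$. This proves (1).

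Fix $x$, and use the coordinates $\kappa$ given by a point $\beta\in A_0$ within $r/10$ of $\tilde x$. The closed $\tilde g$-ball of radius $2r$ about $\tilde x$ is a compact subset of $\kappa^{-1}(B_{3r}(0))$. Since $x$ is arbitrary, $g$ is complete.

If $d(x,x')\le r$, then $x'$ has a lift $y$ with $d(\tilde x,y)=d(x,x')$, and
\[
d_g(x,x')\le(1+C\delta)|\kappa(\tilde x)-\kappa(y)| .
\]
If $d_g(x,x')\le2r$, then lifting a shortest $g$-geodesic gives a lift $y'$ with $d(\tilde x,y')\ge d(x,x')$ and
\[
d_g(x,x')\ge(1-C\delta)|\kappa(\tilde x)-\kappa(y')| .
\]
With Lemma \ref{lem:kappa}, these inequalities give (3), and they give (2) for such pairs. For the general case of (2), divide shortest curves for $d$, and for $g$, into pieces of length at most $r$.

For (4), define
\[
f^i(y)=\inf_{y'\in B_{4r}(\beta)}\bigl(u_\beta^i(y')+d(y,y')\bigr),\qquad 1\le i\le n .
\]
The map $f=(f^1,\dots,f^n)$ is $\sqrt n$-Lipschitz, and it is $C\delta r$-close to $\kappa$. By Brouwer's theorem, $f(B_r(\tilde x))$ contains a ball of radius $r/2$. Hence $\cH^n(B_r(\tilde x))\ge cr^n$.

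Let $k$ be the number of lifts of $x$ in $B_r(\tilde x)$. By Proposition \ref{prop:coh} and a covering argument, $x$ has at most $Ck$ lifts in $B_{2r}(\tilde x)$. By lifting a short curve, each point of $B_r(x)$ has at least $k$ lifts in $B_{2r}(\tilde x)$ and at most $Ck$ lifts in $B_r(\tilde x)$. So
\[
k\vol_g(B_r(x))\le\vol_{\tilde g}(B_{2r}(\tilde x))\le Cr^n\le C\,\cH^n(B_r(\tilde x))\le Ck\,\cH^n(B_r(x)).
\]

Finally, let $X$ be a closed Riemannian manifold. Choose $J$ so large that, in normal coordinates on all $200r_J$-balls, the squared distance functions are $\delta$-close to the Euclidean ones in the scale invariant $C^1$ norm. At scale $r_J$, the map $\Phi$ is then smooth, and it is $C\delta$-close in $C^1$ to the model of a normal coordinate chart. By Lemma \ref{lem:model}(3), $p_J$ is $C\delta$-close in $C^1$ to an isometry in these coordinates.

Replace $h_j$ by $q_j\cdots q_{J-1}p_J$ for $j\le J$. Lemma \ref{lem:kappa} still holds: the inductions in its proof now stop at level $J$, where $p_J$ is $(1+C\delta)$-bi-Lipschitz on each $B_{4r_J}(\beta)$. The new map $h_0$ is a local diffeomorphism for the given smooth structure, and the rest of the proof is unchanged.
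\end{proof}

\section{Nilpotent collapsing structure}

\begin{proof}[Proof of Theorem B]
Let $g_i$ be the metric on $X_i$ given by Theorem A. By (1) and (2), the manifolds $(X_i,g_i)$ have uniformly bounded diameter and uniform bounds on all derivatives of curvature. Pass to a subsequence that converges to a space $X'$ and satisfies the conclusion of Theorem \ref{thm:Fuk}. Let $b_i:X_i\to X'$ be the resulting singular fibrations, and let $c_i:X'\to X_i$ be any right inverses.

Let $a_i:(X_i,d_i)\to X$ be approximations realizing the given convergence. By (3), the maps $a_ic_i:X'\to X$ are asymptotically equicontinuous. So a subsequence converges uniformly to a map $\phi$. By (3) again, $\phi$ is injective and bi-H\"older.

The $g_i$-diameters of the fibers of $b_i$ tend uniformly to zero. By (3), so do their $d_i$-diameters. Hence $\phi b_i$ and $a_i$ are uniformly close, with error tending to zero. It follows that $\phi$ is onto, and that the maps $f_i=\phi b_i$ are $\epsilon_i$-approximations for the original metrics.
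\end{proof}

\begin{proof}[Proof of Theorem C]
We have $|\sec_g|\le\rho^{-2}$. Apply Theorem \ref{thm:CFG} to $\rho^{-2}g$. This gives everything except the last assertion.

Suppose that the orbit of $x$ is a point. Then the connected nilpotent group fixes the lifts of $x$. The deck group acts freely, so it has order at most $k_1$. Hence the $g_\eta$-ball of radius $\min\{\rho_1\rho,r/10\}$ about $x$ has volume at least $c(n,\eta)\rho^n$. By Theorem A(2), this ball lies in $B_r(x)$. Then Theorem A(4) gives $\cH^n(B_\rho(x))\ge c(n,\eta)\rho^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
In (1), Theorem A gives $|\sec_g|\diam_g^2\le C\delta$, and Theorem \ref{thm:GR} applies.

For (2), cover $X$ by $r$-balls with multiplicity at most $C$. Theorem A(4) gives $\vol_g(X)\le C\cH^n(X)$, and $\rho^{-2}g$ has $|\sec|\le1$. Minimal volume bounds the characteristic numbers and the simplicial volume, up to dimensional constants \cite{Gr82}.

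Part (3) follows from the theorem of Petrunin and Tuschmann \cite{PT}: given bounds on $|\sec|$ and diameter, there are only finitely many diffeomorphism types of simply connected closed $n$-manifolds with finite $\pi_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
We have $|\sec_g|\le r^{-2}$. Let $V$ be the $g$-ball of radius $\rho_0r$ about $x$, and put $\rho'=\rho_0r/100$. Then $B_{\rho'}(x)\subset V$. By Lemma \ref{lem:lift}, it suffices to show that a loop $\lambda$ at $x$ of length less than $4\rho'/3$ closes at $\tilde x$ if and only if it is null-homotopic in $B_{\rho'}(x)$. The ball of radius $\rho'/3$ in the universal cover of $B_{\rho'}(x)$ is then isometric to $B_{\rho'/3}(\tilde x)$.

If $\lambda$ closes at $\tilde x$, its lift lies in $B_{2\rho'/3}(\tilde x)$. Contract the lift linearly in the coordinates $\kappa$. By Lemma \ref{lem:kappa}, the homotopy stays in $B_{\rho'}(\tilde x)$, so its projection stays in $B_{\rho'}(x)$.

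Conversely, the lift of $\lambda$ always lies in the $\tilde g$-ball of radius $2\rho'$ about $\tilde x$. The $\tilde g$-exponential map is a diffeomorphism onto this ball, because $\tilde g$ is $C^2$-close to Euclidean in the coordinates $\kappa$. So $\lambda$ is homotopic in $V$ to a $g$-geodesic loop of length less than $2\rho'$, whose lift has the same endpoint. If $\lambda$ is null-homotopic in $B_{\rho'}(x)$, this geodesic loop lifts to a loop in the universal cover of $V$. By Theorem \ref{thm:inj}, it is constant. Hence $\lambda$ closes at $\tilde x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M.~T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992), 67--82.

\bibitem{BBI} D. Burago, Y. Burago and S. Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

\bibitem{CC} J. Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

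\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992), 327--372.

\bibitem{DWY} X. Dai, G. Wei and R. Ye, \emph{Smoothing Riemannian metrics with Ricci curvature bounds}, Manuscripta Math. 90 (1996), 49--61.

\bibitem{FIKLN} C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas and H. Narayanan, \emph{Reconstruction and interpolation of manifolds. I: The geometric Whitney problem}, Found. Comput. Math. 20 (2020), 1035--1133.

\bibitem{FMN} C. Fefferman, S. Mitter and H. Narayanan, \emph{Testing the manifold hypothesis}, J. Amer. Math. Soc. 29 (2016), 983--1049.

\bibitem{F87} K. Fukaya, \emph{Collapsing Riemannian manifolds to ones of lower dimensions}, J. Differential Geom. 25 (1987), 139--156.

\bibitem{F88} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988), 1--21.

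\bibitem{F89} K. Fukaya, \emph{Collapsing Riemannian manifolds to ones with lower dimension II}, J. Math. Soc. Japan 41 (1989), 333--356.

\bibitem{Gi} N. Gigli, \emph{The splitting theorem in non-smooth context}, Mem. Amer. Math. Soc. 317 (2026), no.~1609.

\bibitem{Gr78} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978), 231--241.

\bibitem{Gr82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem{Han} B.-X. Han, \emph{Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds}, Adv. Math. 373 (2020), 107327.

\bibitem{Hu} H. Huang, \emph{Fibrations and stability for compact group actions on manifolds with local bounded Ricci covering geometry}, Front. Math. China 15 (2020), 69--89.

\bibitem{HKRX} H. Huang, L. Kong, X. Rong and S. Xu, \emph{Collapsed manifolds with Ricci bounded covering geometry}, Trans. Amer. Math. Soc. 373 (2020), 8039--8057.

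\bibitem{HW} S. Huang and B. Wang, \emph{Ricci flow smoothing for locally collapsing manifolds}, arXiv:2008.09956.

\bibitem{Ka} V. Kapovitch, \emph{Mixed curvature almost flat manifolds}, Geom. Topol. 25 (2021), 2017--2059.

\bibitem{PWY} P. Petersen, G. Wei and R. Ye, \emph{Controlled geometry via smoothing}, Comment. Math. Helv. 74 (1999), 345--363.

\bibitem{PT} A. Petrunin and W. Tuschmann, \emph{Diffeomorphism finiteness, positive pinching, and second homotopy}, Geom. Funct. Anal. 9 (1999), 736--774.

\bibitem{Re} E.~R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.

\bibitem{Ro} X. Rong, \emph{Collapsed manifolds with local Ricci bounded covering geometry}, Sci. China Math. 69 (2026), 1585--1614; numbering as in arXiv:2211.09998.

\bibitem{Ruh} E.~A. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. 17 (1982), 1--14.

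\bibitem{W0} J. Wang, \emph{$\RCD^*(K,N)$ spaces are semi-locally simply connected}, J. Reine Angew. Math. 806 (2024), 1--7.

\bibitem{W1} J. Wang, \emph{Non-collapsed RCD spaces with locally bounded covering geometry}, Adv. Math. 507 (2026), 111373.

\bibitem{W2} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.

\bibitem{ZZ} S. Zamora and X. Zhu, \emph{Topological rigidity of small $\RCD(K,N)$ spaces with maximal rank}, Nonlinear Anal. 267 (2026), 114046.

\end{thebibliography}

\end{document}
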